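\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{thm-restate}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\setminus}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{notation*}{Notation}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\FSym}{\operatorname{FSym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\FFF}{\operatorname{F}}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
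\newcommand{\R}{\mathbb R}
\newcommand{\Ra}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Pa}{\mathcal P}
\newcommand{\sd}{\mathbin{\triangle}}
\renewcommand{\wr}{\operatorname{\,wr\,}}

\title[Rigidity of Houghton Groups]{Quasi-isometric rigidity of Houghton Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Finiteness properties distinguish the Houghton groups $H_n$ from one another, but not from their subgroups of full Hirsch length. We prove that for $n\ge3$ the large-scale geometry of $H_n$ determines it among all finitely generated groups: a group quasi-isometric to $H_n$ is, modulo a finite normal subgroup, commensurable with $H_n$.

The proof reconstructs the ray system from a measured coupling. Along the way we show that these groups have Shalom's property $H_T$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

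By a theorem of Brown \cite{Brown}, the Houghton group $H_n$ has type $\FFF_{n-1}$ and does not have type $\FP_n$. These conditions are quasi-isometry invariants \cite{Alonso}, so no two of $H_2,H_3,\ldots$ are quasi-isometric. They are far from characterising $H_n$: Cox, Kropholler and Martino \cite{CKM} have shown that, for $n\ge3$, they are shared by every subgroup of full Hirsch length. The purpose of this paper is to determine all the groups that are quasi-isometric to $H_n$.

\begin{notation*}
We put $\N=\{0,1,2,\ldots\}$. Permutations act on the right, and $\sd$ denotes symmetric difference.
\end{notation*}

The \emph{ray system} $\Ra=\{1,\ldots,n\}\times\N$ is the union of the rays $R_i=\{i\}\times\N$. A permutation $g$ of $\Ra$ belongs to Houghton's group $H_n$ \cite{Houghton} if there are integers $t_i(g)$ such that $(i,\ell)g=(i,\ell+t_i(g))$ for all but finitely many $(i,\ell)$. The homomorphism $t=(t_1,\ldots,t_n)$ maps $H_n$ onto the zero-sum vectors in $\Z^n$, and its kernel is the group $\FSym(\Ra)$ of finitary permutations. A subgroup has \emph{full Hirsch length} if its image under $t$ has rank $n-1$.

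Here is our main result.

\begin{restatable*}{theorem}{main}\label{main}
Let $n\ge3$. A finitely generated group $G$ is quasi-isometric to $H_n$ if and only if there is a homomorphism $\rho:G\to\Sym(\Ra)$ with finite kernel such that $\rho(G)\cap H_n$ has finite index in both $\rho(G)$ and $H_n$.
\end{restatable*}

In particular such a group is elementary amenable of Hirsch length $n-1$ and is not residually finite.

Among amenable groups of exponential growth, rigidity in this strong form is known for the soluble Baumslag--Solitar groups, by Farb and Mosher \cite{FM}. It fails for lamplighter groups \cite{Dyubina}. Eskin, Fisher and Whyte \cite{EFW} described the groups quasi-isometric to a lamplighter group or to Sol, and a recent preprint \cite{OAI} shows that the class of virtually polycyclic groups is closed under quasi-isometry. Closer to our subject, Genevois and Tessera \cite{GT} study quasi-isometries between infinitely presented groups of the form $\FSym(\Gamma)\rtimes\Gamma$. For the Houghton groups themselves, the closest work we know is that of Burillo, Cleary, Martino and R\"over \cite{BCMR}, who estimated the word metric, computed the abstract commensurator and embedded it in the quasi-isometry group.

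The structure theorem of \cite{CKM} says that, for $n\ge3$, a subgroup of $H_n$ of full Hirsch length is abstractly commensurable to a multi-wreath product $\mathcal W\wr\Gamma$. Here $\Gamma\le H_n$ has full Hirsch length, its orbits $\Omega_1,\ldots,\Omega_k$ are infinite, it contains each $\Alt(\Omega_j)$, and the base has one copy of a finite group $W_j$ for each point of $\Omega_j$. Our theorem decides which of these groups have the geometry of $H_n$.

\begin{restatable*}{corollary}{largesub}\label{largesub}
Let $n\ge3$, let $G\le H_n$ have full Hirsch length, and let $\mathcal W\wr\Gamma$ be an associated multi-wreath product. The following are equivalent.
\begin{enumerate}[(i)]
\item $G$ is quasi-isometric to $H_n$.
\item $k=1$ and $W_1$ is trivial.
\item $G$ is abstractly commensurable to $H_n$.
\end{enumerate}
\end{restatable*}

We do not classify individual quasi-isometries. Instead we follow Gromov and Shalom \cite{Gromov,Shalom} in replacing a quasi-isometry by a measure space with two commuting actions, called a \emph{coupling} (Definition~\ref{def:coupling}). Let $\Sc$ be the group of permutations $g$ of $\Ra$ for which every $R_ig\sd R_i$ is finite. Let $\widehat\Sc$ be generated by $\Sc$ and the \emph{ray permutations} $(i,\ell)\mapsto(i\pi,\ell)$, so that $\Sc$ is normal of index $n!$ in $\widehat\Sc$. The central step is the following.

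\begin{restatable*}{theorem}{taut}\label{taut}
Let $n\ge3$ and let $\Sigma$ be a coupling of $H_n$ with itself. There is a measurable map $\theta:\Sigma\to\widehat\Sc$ such that $\theta(\lambda z\gamma)=\lambda\theta(z)\gamma$ for all $\lambda,\gamma\in H_n$ and almost all $z\in\Sigma$.
\end{restatable*}

\begin{remark*}
A third ray is needed in Sections \ref{sec:hilbert}, \ref{sec:rays} and \ref{sec:points}, and finite presentability is needed in Section~\ref{sec:image}. We prove nothing about $H_2$. Our first step, Theorem~\ref{HT}, is false for that group by work of Brieussel and Zheng \cite{BZ}.
\end{remark*}

\noindent\textit{Organisation}. In Section~\ref{sec:hilbert} we show that $H_n$ has Shalom's property $H_T$. In Section~\ref{sec:rays} we deduce that a self-coupling respects the stabilisers of the rays, and in Section~\ref{sec:points} we recover the individual points of $\Ra$, which proves Theorem~\ref{taut}. An argument of Furman \cite{Furman} then produces $\rho$. In Section~\ref{sec:image} we show that its image is virtually a primitive subgroup of full Hirsch length, so that a result of \cite{CKM} identifies it. The kernel is shown to be finite by a counting argument in Section~\ref{sec:final}.

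\section{Preliminaries}

From now on $n\ge3$ and $H=H_n$.

\begin{notation}
For $i\ne j$ let $g_{ij}\in H$ send $(i,0)$ to $(j,0)$, send $(i,\ell+1)$ to $(i,\ell)$ and $(j,\ell)$ to $(j,\ell+1)$, and fix the other rays. These elements generate $H$, and $|g|$ denotes word length with respect to them. We write $R_i[q]=\{(i,\ell):\ell\ge q\}$, and $H^{(i)}$ for the pointwise stabiliser of $R_i$.
\end{notation}

It helps to think of the rays as stacks, so that $g_{ij}$ moves the top item of stack $i$ to stack $j$. Selecting items one at a time shows that any permutation of the first $w$ points of a ray has length $O(w^2)$. The formula $t_i(g)=|R_i\setminus R_ig|-|R_ig\setminus R_i|$ extends $t$ to a homomorphism on $\Sc$ with the same image.

We shall use the following consequence of the Jordan--Wielandt theorem.

\begin{theorem}[\cite{CKM}, \S5]\label{primitive}
A subgroup of $H$ of full Hirsch length which acts primitively on $\Ra$ contains $\Alt(\Ra)$ and has finite index in $H$.
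\end{theorem}

\subsection*{Depth}

The first of the following quantities appears in \cite{BCMR}.

\begin{definition}
The \emph{depth} $d_i(g)$ of $g\in H$ is the least $d\in\N$ such that $(i,\ell)g=(i,\ell+t_i(g))$ for all $\ell\ge d$. We put
\begin{gather*}
\hat d_i(g)=d_i(g)+d_i(g^{-1}),\qquad b_i(g)=\min\{d_i(g),d_i(g^{-1})\},\\
m_i(g,h)=d_i(g^{-1}h)-t_i(g).
\end{gather*}
\end{definition}

The possible contents of stack $i$ form a tree, and $m_i(g,h)$ is the level at which the contents for $g$ and for $h$ branch apart. The next lemma contains all that we need of this picture.

\begin{lemma}\label{depth}
Let $g,h,k\in H$.
\begin{enumerate}[(i)]
\item $d_i(g^{-1})=d_i(g)+t_i(g)$, and $|R_ig\sd R_i|\le\hat d_i(g)$.
\item $d_i(gh)\le\max\{d_i(g),\,d_i(h)-t_i(g)\}\le d_i(g)+d_i(h)$. In particular $d_i(g)\le|g|$.
\item $m_i$ is symmetric, and $m_i(g,k)\le\max\{m_i(g,h),m_i(h,k)\}$, with equality if the two terms on the right differ.
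\item Given $r_1,\ldots,r_n\in\N$, only finitely many $g$ satisfy $d_j(g)\le r_j$ for all $j$. At most $(r_1+\cdots+r_n)!$ of them have a given value of $t(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $g$ translates $R_i[d_i(g)]$ onto $R_i[d_i(g)+t_i(g)]$. Applying this to $g$ and to $g^{-1}$ gives (i). Composing two such translations gives (ii), as $-t_i(g)\le d_i(g)$. The symmetry and the inequality in (iii) restate (i) and (ii), and the case of equality follows as it does for any ultrametric. In (iv), the zero-sum vector $t(g)$ satisfies $t_j(g)\ge-r_j$. Once it is fixed, $g$ is determined by a bijection between two sets of size $\sum r_j$.
\end{proof}

The next observation is a crude form of a theorem in \cite{BPP}.

\begin{lemma}\label{centre}
Let $\mathcal A$ be a non-empty family of subsets of a set, with $|A\sd A'|\le C$ for all $A,A'\in\mathcal A$. Then $\mathcal A$ has a \emph{centre}: a set $Z$, depending on $\mathcal A$ equivariantly under permutations, with $|Z\sd A|\le4C$ for all $A\in\mathcal A$.
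\end{lemma}
\begin{proof}
The indicator functions lie in a single coset of $\ell^2$ and have a circumcentre $z$ there, with $\|z-1_A\|^2\le C$. Take $Z=\{x:z(x)>1/2\}$.
\end{proof}

\subsection*{Couplings}

All measure spaces are standard and $\sigma$-finite, and invariant null sets are discarded without comment.

\begin{definition}\label{def:coupling}
A \emph{coupling} of $H$ with a finitely generated group $G$ is a non-null measure space $(\Sigma,\mu)$ with commuting free measure-preserving actions, of $H$ on the left and of $G$ on the right. These are required to have fundamental domains $X$ for $H$ and $Y$ for $G$, of finite measure, such that a set is covered by finitely many $H$-translates of $X$ if and only if it is covered by finitely many $G$-translates of $Y$. Such sets are called \emph{bounded}.
\end{definition}

This is usually called a uniform measure equivalence.

\begin{fact}[\cite{Shalom}, \S2.1]\label{exists}
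A finitely generated group $G$ that is quasi-isometric to the amenable group $H$ is amenable, and there is a coupling of $H$ with $G$.
\end{fact}

Indeed, there is a locally compact space on which the two groups act freely with compact open fundamental domains, and a $G$-invariant probability measure on its compact quotient by $H$ supplies $\mu$. A coupling remains one if we pass to an invariant subset of positive measure or to a finite index subgroup of $G$.

We normalise so that $\mu(X)=1$. For $\xi\in X$ and $g\in G$ write
\[
\xi g=\alpha(g,\xi)\,(\xi\cdot g),\qquad\alpha(g,\xi)\in H,\quad\xi\cdot g\in X.
\]
This defines a measure-preserving action of $G$ on $X\cong H\backslash\Sigma$, and the \emph{cocycle} $\alpha$ satisfies $\alpha(gh,\xi)=\alpha(g,\xi)\alpha(h,\xi\cdot g)$. In the same way $H$ preserves a finite measure on $\Sigma/G$. The condition on bounded sets gives:
\begin{enumerate}[(C1)]
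\item each set $\alpha(g,X)$ is finite, and so $|\alpha(g,\xi)|=O(|g|)$ uniformly in $\xi$;
\item for each finite $F\subset H$, only finitely many sets $\alpha(g,X)$, $g\in G$, meet $F$.
\end{enumerate}
In (C2) we mean that only finitely many $g$ have this property. It follows that the maps $\alpha(\cdot,\xi)$ have fibres of uniformly bounded size.

A family of real functions on a finite measure space is \emph{tight} if for each $\epsilon>0$ there is $M$ such that $\mu\{|f|>M\}<\epsilon$ for every member $f$. Tightness is preserved by sums of boundedly many terms and by composition with measure-preserving maps.

\begin{lemma}\label{finiteorbit}
Let a group preserve a finite measure. Almost every value of an equivariant measurable map to a countable set lies in a finite orbit.
\end{lemma}
\begin{proof}
The fibres over the points of an orbit all have the same measure.
\end{proof}

\begin{lemma}\label{ascend}
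If $a\in G$ and $t_j\alpha(a^m,\xi)\to+\infty$ as $m\to\infty$, then
\[
\sup_{m\ge0}d_j\alpha(a^m,\xi)<\infty.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{depth}(ii), $d_j\alpha(a^m,\xi)$ is at most the maximum over $k<m$ of $d_j\alpha(a,\xi\cdot a^k)-t_j\alpha(a^k,\xi)$. Now use (C1).
\end{proof}

The following is a version of the principle, due to Moore and Schmidt \cite{MS}, that tight cocycles are coboundaries.

\begin{lemma}\label{goodset}
Let $L\le G$ be amenable and let $S\subseteq H$. Suppose that for each $g\in L$ we have $\alpha(g,\xi)\in S$ with probability at least $1-\epsilon$. Then there is $E\subseteq X$ with $\mu(E)\ge1-2\epsilon$ such that $\alpha(g,\xi)\in SS^{-1}$ whenever $g\in L$ and $\xi,\xi\cdot g\in E$.
\end{lemma}
\begin{proof}
Take asymptotically left-invariant probability measures $\nu_k$ on $L$, and let $f_k(\xi)=\nu_k\{h:\alpha(h,\xi)\notin S\}$. By weak compactness in $L^2$ and Mazur's lemma, we may replace the $\nu_k$ by convex combinations of later terms so that $f_k$ converges almost everywhere to some $f$. Then $\int f\le\epsilon$, and we put $E=\{f<1/2\}$. If $\xi,\xi\cdot g\in E$ and $k$ is large, then each of the conditions $\alpha(gh,\xi)\in S$ and $\alpha(h,\xi\cdot g)\in S$ holds for a set of $h$ of $\nu_k$-measure greater than $1/2$. Some $h$ satisfies both, and $\alpha(g,\xi)=\alpha(gh,\xi)\alpha(h,\xi\cdot g)^{-1}$.
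\end{proof}

\section{Houghton groups acting on Hilbert space}\label{sec:hilbert}

Let $B_r=\{(i,\ell):1\le i\le n,\ \ell<r\}$. Most elements of $\Sym(B_r)$ have word length of order $r\log r$, see \cite{BCMR}. We first show that the logarithm is invisible in Hilbert space. The inequality for commuting involutions in the proof is a case of Enflo's cube inequality \cite{Enflo}.

\begin{lemma}\label{linear}
Let $H$ act on a real Hilbert space by affine isometries, and let $\beta(g)$ be the distance through which $g$ moves a given point $o$. There is $C$ such that $\beta(g)\le Cr$ for all $r$ and all $g\in\Sym(B_r)$.
\end{lemma}
\begin{proof}
Rescale so that $\beta(g)\le|g|$. Let $I_r=B_r\cap R_1$ and let $D(r)$ be the maximum of $\beta$ on $\Sym(I_r)$. Any $S\subseteq B_r$ is carried onto $I_{|S|}$ by an element of length at most $3nr$: gather $B_r$ on stack $1$, deal the items of $S$ to stack $2$ and the rest to stack $3$, and return $S$ to stack $1$. Hence
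\begin{equation}\label{eq:gather}
\beta(g)\le6nr+D(|S|)\qquad\text{for }g\in\Sym(S),\ S\subseteq B_r.
\end{equation}

If $s_1,\ldots,s_m$ commute and square to $1$, then $\beta(s_1\cdots s_m)^2\le\sum\beta(s_k)^2$. To see this, take a common fixed point as origin and decompose $o$ into joint eigenvectors. For $s\in\langle s_1,\ldots,s_m\rangle$, the number $\beta(s)^2/4$ is the sum of the squared norms of the components negated by $s$. A component negated by the product is negated by one of the factors.

Each element of $\Sym(I_r)$ is a product of two elements of order at most $2$. Each of these is a product of $64$ such elements with disjoint supports of size at most $r/64+2$. For $r\ge128$ we obtain from \eqref{eq:gather}
\[
D(r)\le2\sqrt{64}\,\bigl(6nr+D(\lfloor r/32\rfloor)\bigr)=96nr+16D(\lfloor r/32\rfloor).
\]
By induction $D(r)=O(r)$. Now apply \eqref{eq:gather} with $S=B_r$.
\end{proof}

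The next statement is Shalom's property $H_T$ \cite{Shalom}.

\begin{theorem}\label{HT}
Let $H$ act by affine isometries on a real Hilbert space $V$, and suppose that the linear part $\pi$ has no non-zero invariant vector. Then for every $\epsilon>0$ some point is moved less than $\epsilon$ by every generator.
\end{theorem}
\begin{proof}
The $\FSym(\Ra)$-invariant vectors form a subrepresentation, and we may treat it and its orthogonal complement separately.

Suppose first that $\pi$ is trivial on the torsion group $\FSym(\Ra)$. Then so is the affine action, which therefore factors through $\Z^{n-1}$. If $u(g)$ is the image of $0$ under $g$, commutativity gives $u(g)(\pi(h)-1)=u(h)(\pi(g)-1)$. Average over $g$ in large cubes of $\Z^{n-1}$. By the mean ergodic theorem, the averages $v$ of $u(g)$ satisfy $v\pi(h)+u(h)-v\to0$, as required.

Now suppose that no non-zero vector is $\FSym(\Ra)$-invariant. For $\mathbf r\in\N^n$ let $B(\mathbf r)=\{(i,\ell):\ell<r_i\}$, and let $v_{\mathbf r}$ be the nearest point to $0$ that is fixed by $\Sym(B(\mathbf r))$. It is the barycentre of the orbit of $0$, so $\|v_{\mathbf r}\|\le C\max r_i$ by Lemma~\ref{linear}. Let $g$ be a generator and let all $r_i$ be positive. Then $B(\mathbf r)g=B(\mathbf r+t(g))$. Since nearest point projection does not increase distances,
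\[
\|v_{\mathbf r}g-v_{\mathbf r+t(g)}\|\le\|u(g)\|.
\]
Let $w_r$ be the average of the $v_{\mathbf r}$ over the integer points of $[r,2r)^n$. This cube differs from its translate by $t(g)$ in at most $4r^{n-1}$ points. Hence the vectors $w_rg-w_r$ are bounded independently of $r$.

Both $w_r$ and $w_rg$ are fixed by $\Sym(B_{r-1})$, so their difference is invariant under $\pi(\Sym(B_{r-1}))$. The projections onto these spaces of invariant vectors decrease strongly to $0$. Thus $w_rg-w_r\to0$ weakly, for all generators $g$ at once. By Mazur's lemma, a suitable convex combination of the $w_r$ is moved less than $\epsilon$ by every generator.
\end{proof}

\section{Self-couplings and stabilisers of rays}\label{sec:rays}

In this section and the next, $\Sigma$ is a coupling of $H$ with itself, with cocycle $\alpha$. Our goal here is Proposition~\ref{walls}.

\subsection*{The drift}

Define the \emph{drift} $\chi_j(\gamma,\cdot)$ to be the conditional expectation of $t_j\alpha(\gamma,\cdot)$ with respect to the $H$-invariant subsets of $X$. For almost every $\xi$ the map $\chi_j(\cdot,\xi)$ is a homomorphism $H\to\R$, and hence a linear combination of the $t_i$. The next lemma is an instance of Shalom's transfer of cohomology.

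\begin{lemma}\label{drift}
For almost every $\xi$ we have $t_j\alpha(a^m,\xi)/m\to\chi_j(a,\xi)$ for all $a\in H$, and $\chi_j(\cdot,\xi)\ne0$.
\end{lemma}
\begin{proof}
The additive cocycle $t_j\alpha-\chi_j$ defines an affine isometric action on the orthogonal complement of the invariant functions in $L^2(X)$. By Theorem~\ref{HT}, for each $\epsilon>0$ there is $\phi\in L^2(X)$, which we may take to be bounded, such that
\begin{equation}\label{eq:almost}
\|t_j\alpha(\gamma,\xi)-\chi_j(\gamma,\xi)+\phi(\xi\cdot\gamma)-\phi(\xi)\|_{L^2(X)}\le\epsilon|\gamma|\qquad(\gamma\in H).
\end{equation}
Therefore $t_j\alpha(a^m,\cdot)/m\to\chi_j(a,\cdot)$ in $L^2$. By Birkhoff's theorem the convergence also holds almost everywhere.

Suppose that $\chi_j(\cdot,\xi)=0$ on a set of positive measure. Restricting the coupling, we may assume that this set is $X$. Define $F$ on $\Sigma$ by $F(\lambda\xi)=t_j(\lambda)+\phi(\xi)$. The function $F(z\gamma)-F(z)$ is invariant under the left action, and on $X$ it is the function estimated in \eqref{eq:almost}. Fix $\lambda$ with $t_j(\lambda)=1$. As $\lambda Y$ is a bounded fundamental domain for the right action, there is a finite partition $Y=\bigsqcup_\gamma Y_\gamma$ with $\lambda Y=\bigsqcup_\gamma Y_\gamma\gamma$. Thus
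\[
\mu(Y)=\int_{\lambda Y}F-\int_YF=\sum_\gamma\int_{Y_\gamma}\bigl(F(z\gamma)-F(z)\bigr)\,d\mu(z).
\]
Since $Y$ is bounded, the right-hand side is at most $C\epsilon$ with $C$ independent of $\epsilon$. This is a contradiction.
\end{proof}

\subsection*{Permutations far along a ray}

Fix $i$. Let $L_\ell$ be the symmetric group on the $w=\lfloor\ell^{1/3}\rfloor$ consecutive points of $R_i$ starting at $(i,\ell)$. Its elements have length $O(\ell)$, while its order grows faster than any power of $\ell$. Call an index $j$ \emph{passive} if there is $a\in H$ with $t_i(a)<0$ and $\chi_j(a,\xi)>0$ for almost every $\xi$.

\begin{lemma}\label{branch}
\begin{enumerate}[(i)]
\item Let $j$ be passive and $\epsilon>0$. There are $M$ and $E\subseteq X$ with $\mu(E)>1-\epsilon$ such that, for all large $\ell$, we have $b_j\alpha(s,\xi)\le M$ whenever $s\in L_\ell$ and $\xi,\xi\cdot s\in E$.
\item Suppose that every $j\ne j_0$ is passive, and let $M'\ge0$. For $(s,\xi)$ chosen at random in $L_\ell\times X$, the probability that $b_{j_0}\alpha(s,\xi)\le M'$ tends to $0$ as $\ell\to\infty$.
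\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $a$ as in the definition of passive. By Lemmas \ref{drift} and \ref{ascend}, for large $M$ the set
\[
E=\{\xi:\ d_j\alpha(a^m,\xi)\le M\text{ and }t_j\alpha(a^m,\xi)\ge m/M-M\text{ for all }m\ge0\}
\]
has measure greater than $1-\epsilon$. Let $m=\lfloor(\ell-d_i(a))/|t_i(a)|\rfloor$. For $s\in L_\ell$, the conjugate $s'=a^{-m}sa^m$ permutes the first $w+O(1)$ points of $R_i$, so $|s'|=O(w^2)=o(m)$. Put $g=\alpha(s,\xi)$ and
\[
h=g\,\alpha(a^m,\xi\cdot s)=\alpha(a^m,\xi)\,\alpha(s',\xi\cdot a^m).
\]
Let $\xi,\xi\cdot s\in E$. The first expression gives $m_j(g,h)\le M-t_j(g)$. For large $\ell$ the second, with Lemma~\ref{depth}(ii) and (C1), gives $m_j(1,h)=d_j(h)\le M$. Hence $d_j(g)\le\max\{M,M-t_j(g)\}$, which says that $b_j(g)\le M$.

(ii) Given $\epsilon>0$, choose $M$ and $E$ as in (i) for all $j\ne j_0$ simultaneously. Fix $\xi$, and put $f=\alpha(\cdot,\xi)$ and $L'=\{s\in L_\ell:\xi\cdot s\in E\}$. We claim that, for large $\ell$, given $s_0\in L'$ and $\mathbf v\in\Z^n$ there is at most one $s\in L'$ with
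\[
t(f(s))=\mathbf v\quad\text{and}\quad d_{j_0}\bigl(f(s)^{-1}f(s_0)\bigr)\le M'.
\]
Let $s,s'$ be two such elements and put $g=f(s)^{-1}f(s')=\alpha(s^{-1}s',\xi\cdot s)$. Then $t(g)=0$, so (i) gives $d_j(g)\le M$ for $j\ne j_0$. Also $d_{j_0}(g)\le M'$, by Lemma~\ref{depth}(iii) applied to $f(s),f(s_0),f(s')$. By Lemma~\ref{depth}(iv) and (C2), $s^{-1}s'$ lies in a finite set independent of $\ell$ and $\xi$. For large $\ell$ this set contains no non-trivial element of $L_\ell$, and the claim follows.

Only $O(\ell^n)$ vectors $\mathbf v$ occur. Hence at most $O(\ell^n)|L_\ell|$ pairs $(s,s_0)$ in $L'\times L'$ have $b_{j_0}\alpha(s^{-1}s_0,\xi\cdot s)\le M'$. Divide by $|L_\ell|^2$ and integrate over $\xi$. Since $(s^{-1}s_0,\xi\cdot s)$ is uniformly distributed in $L_\ell\times X$, the probability in question is at most $2\epsilon+O(\ell^n)/|L_\ell|$.
\end{proof}

\begin{proposition}\label{align}
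For almost every $\xi$ there is a permutation $\pi$ of $\{1,\ldots,n\}$ such that $\chi_{i\pi}(\cdot,\xi)$ is a positive multiple of $t_i$ for each $i$.
\end{proposition}
\begin{proof}
No $t_i$ is a positive multiple of another. So it suffices to fix $i$ and show that, almost everywhere, some $\chi_j$ is a positive multiple of $t_i$. Suppose that this fails on a set of positive measure. At each point of that set, and for each $j$, there is $a_j\in H$ with $t_i(a_j)<0<\chi_j(a_j,\xi)$, because $\chi_j\ne0$. As $H$ is countable, the same $a_1,\ldots,a_n$ serve on an invariant set of positive measure. In the corresponding smaller coupling every index is passive. Then part (i) of Lemma~\ref{branch}, with $j=1$ and $\epsilon=1/4$, contradicts part (ii) with $j_0=1$.
\end{proof}

Call $\Sigma$ \emph{aligned} if $\pi$ is almost everywhere the identity. In general $\Sigma$ is a finite disjoint union of couplings, each of which becomes aligned when its left action is composed with conjugation by a ray permutation.

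\begin{proposition}\label{walls}
If $\Sigma$ is aligned then, for each $i$, the functions $\hat d_i\alpha(k,\cdot)$ with $k\in H^{(i)}$ form a tight family.
\end{proposition}
\begin{proof}
Consider elements of $H^{(i)}$ of the following two kinds, where $i,j,l$ are distinct:
\[
\text{(a) }k\in\FSym(R_j),\qquad\text{(b) }k=g_{ji}^mg_{il}^m\text{ with }m\ge0.
\]
An element of kind (b) transfers the top $m$ items of stack $j$ to stack $l$. Thus any element of $H^{(i)}$ becomes finitary after multiplication by $n-2$ elements of kind (b), and is then of kind (a) after conjugation by a product of $n-2$ more. As $\hat d_i$ is subadditive, it suffices to treat these two kinds.

By Lemmas \ref{drift} and \ref{ascend}, the function
\[
D(\eta)=\max_{l\ne i}\,\sup_{m\ge0}\,d_i\alpha(g_{li}^m,\eta)
\]
is finite almost everywhere. Given $k$ of either kind and finitely many points $\eta\in X$, there are $\gamma_1,\gamma_2\in H$ such that at these points
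\begin{equation}\label{eq:peak}
k\gamma_2=\gamma_1,\qquad d_i\alpha(\gamma_1,\eta)\le D(\eta),\qquad d_i\alpha(\gamma_2,\eta)\le D(\eta).
\end{equation}
In case (b) take $\gamma_1=g_{ji}^m$ and $\gamma_2=g_{li}^m$. In case (a), $k$ commutes with $g_{li}$. We take $\gamma_2=g_{li}^m$ and $\gamma_1=g_{li}^mk$, with $m$ so large that $t_i\alpha(g_{li}^m,\eta)$ exceeds the depth of every element of $\alpha(k,X)$, and use Lemma~\ref{depth}(ii).

Let $\epsilon>0$ and choose $M$ with $\mu\{D>M\}<\epsilon$. Every $j\ne i$ is passive, as $a=g_{ij}$ shows. By Lemma~\ref{branch}(ii) there is $s\in\FSym(R_i)$ such that $b_i\alpha(s,\cdot)>M$ with probability greater than $1-\epsilon$. Note that $s$ does not depend on $k$ and commutes with it. With probability at least $1-6\epsilon$, we have $D\le M$ at the four points $\xi$, $\xi\cdot s$, $\xi\cdot k$, $\xi\cdot ks$, and $b_i\alpha(s,\cdot)>M$ at $\xi$ and $\xi\cdot k$. Fix such a $\xi$, put $f=\alpha(\cdot,\xi)$, and choose $\gamma_1,\gamma_2$ as in \eqref{eq:peak} for these four points. Then
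\begin{align*}
m_i(f(1),f(\gamma_1))&\le M-t_if(1)<m_i(f(1),f(s)),\\
m_i(f(s),f(s\gamma_1))&\le M-t_if(s)<m_i(f(1),f(s)).
\end{align*}
By Lemma~\ref{depth}(iii), $m_i(f(\gamma_1),f(s\gamma_1))=m_i(f(1),f(s))$. In the same way $m_i(f(k\gamma_2),f(ks\gamma_2))=m_i(f(k),f(ks))$. But $k\gamma_2=\gamma_1$ and $ks\gamma_2=s\gamma_1$. The two right-hand sides are therefore equal, that is,
\[
d_i\alpha(s,\xi)=d_i\alpha(s,\xi\cdot k)-t_if(k).
\]
So $|t_if(k)|\le C$, where $C$ is the maximum of $d_i$ on $\alpha(s,X)$. Finally
\[
d_if(k)\le\max\{m_i(f(1),f(\gamma_1)),\,m_i(f(k),f(k\gamma_2))\}\le M+C.
\]
Hence $\hat d_if(k)\le2M+3C$, and this bound depends only on $\epsilon$.
\end{proof}

\section{Recovering the ray system}\label{sec:points}

Let $S_i=H^{(i)}\times\FSym(R_i)$ be the setwise stabiliser of $R_i$, and let $Q=\bigcap S_i=\prod\FSym(R_i)$. Say that $U\subseteq\Ra$ is \emph{close} to $R_i$ if $U\sd R_i$ is finite. Let $\Pa$ be the countable set of partitions $(U_1,\ldots,U_n)$ of $\Ra$ in which each $U_i$ is close to $R_i$. The group $H$ is transitive on $\Pa$, and $Q$ is the stabiliser of $P=(R_1,\ldots,R_n)$. Since $Q$ has no finite orbit on $\Ra$, its only finite orbit on $\Pa$ is $\{P\}$.

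\begin{lemma}\label{sets}
If $\Sigma$ is aligned, there are measurable maps $A_i$ from $\Sigma$ to the sets close to $R_i$ such that $A_i(\lambda z\gamma)=A_i(z)\lambda^{-1}$ for $\lambda\in H$ and $\gamma\in S_i$.
\end{lemma}
\begin{proof}
The functions $e_i(g)=|R_ig\sd R_i|$ are subadditive and invariant under inversion, and they satisfy $e_i\le\hat d_i$ and $e_i\le\sum_{j\ne i}e_j$. As $\FSym(R_i)\le H^{(j)}$ for all $j\ne i$, Proposition~\ref{walls} shows that the functions $e_i\alpha(\gamma,\cdot)$ with $\gamma\in S_i$ are tight. Lemma~\ref{goodset} now gives sets $E_1,E_2,\ldots$, with measures tending to $1$, such that each family
\[
\mathcal A_k(\xi)=\{R_i\,\alpha(\gamma,\xi)^{-1}:\ \gamma\in S_i,\ \xi\cdot\gamma\in E_k\}
\]
has bounded symmetric differences. For $\gamma\in S_i$ we have $\mathcal A_k(\xi\cdot\gamma)=\mathcal A_k(\xi)\alpha(\gamma,\xi)$. Let $A_i(\xi)$ be the centre (Lemma~\ref{centre}) of the first non-empty $\mathcal A_k(\xi)$, and put $A_i(\lambda\xi)=A_i(\xi)\lambda^{-1}$. This is measurable, because the circumcentre of a countable bounded set is the limit of the circumcentres of an exhausting sequence of finite subsets.
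\end{proof}

The sets $A_i(z)$ partition $\Ra$ up to a finite error. The key point is that there is no error at all.

\begin{lemma}\label{partition}
For almost every $z$, the tuple $A(z)=(A_1(z),\ldots,A_n(z))$ lies in $\Pa$, and the rule $P\gamma^{-1}\mapsto A(z\gamma)$ defines a bijection $\Pa\to\Pa$.
\end{lemma}
\begin{proof}
Let $Z(z)$ be the finite set of points that do not lie in exactly one $A_i(z)$. Assigning these points to the first part only, we obtain a map $A':\Sigma\to\Pa$ with $A'(\lambda zq)=A'(z)\lambda^{-1}$ for $\lambda\in H$ and $q\in Q$. Such a map exists for every self-coupling, since we can align its pieces and then undo the ray permutations, renumbering the parts. Apply this to $\Sigma$ with its two actions interchanged. We obtain $B':\Sigma\to\Pa$ with $B'(qz\gamma)=B'(z)\gamma$ for $q\in Q$ and $\gamma\in H$.

The set $W=\{z:A'(z)=P\}$ is invariant under $Q$ on both sides, and meets each left $H$-orbit in a single left $Q$-orbit. So $Q\backslash W\cong X$ carries a finite measure that is invariant under the right action of $Q$. The map $B'$ descends to this space, and Lemma~\ref{finiteorbit} shows that $B'=P$ on $W$. By symmetry $W=\{z:B'(z)=P\}$.

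Hence $W/Q\cong\Sigma/H$ carries a finite measure that is invariant under the left action of $Q$. The map $Z$ descends to this space, and Lemma~\ref{finiteorbit} shows that $Z$ is empty on $W$. It is then empty on $HW=\Sigma$, so $A=A'$. Finally,
\[
A(z\gamma)=P\lambda\iff\lambda z\gamma\in W\iff B'(\lambda z)=P\gamma^{-1}.
\]
So $P\lambda\mapsto B'(\lambda z)$ is inverse to the given map.
\end{proof}

It remains to see that this bijection is induced by a permutation of $\Ra$. The argument is a relative of Arrow's theorem and of the Galvin--Horn description of ultrafilters by partitions into three parts \cite{GH}.

\taut

\begin{proof}
We may assume that $\Sigma$ is aligned: the general case follows on multiplying $\theta$, on each piece, by a ray permutation. Fix $z$ in the invariant conull set given by Lemma~\ref{partition}. For $U$ close to $R_i$, choose $\gamma\in H$ with $U\gamma=R_i$, and let $\phi_i(U)$ be the indicator function of $A_i(z\gamma)$. This does not depend on the choice of $\gamma$. By Lemma~\ref{partition},
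\begin{equation}\label{eq:sum}
\phi_1(U_1)+\cdots+\phi_n(U_n)=1\qquad\text{for all }(U_1,\ldots,U_n)\in\Pa.
\end{equation}

Let $x\in\Ra$ and $i\ne j$. Let $U$ and $V$ be disjoint sets, close to $R_i$ and $R_j$, neither of which contains $x$. As $n\ge3$, the points outside $U\cup V\cup\{x\}$ can be shared among the other $n-2$ parts. Comparing \eqref{eq:sum} for the two ways of placing $x$ gives
\[
\phi_i(U\cup\{x\})-\phi_i(U)=\phi_j(V\cup\{x\})-\phi_j(V).
\]
Any two choices of $U$ are disjoint from a common choice of $V$. So this difference is a function $\Delta_x:\Ra\to\{-1,0,1\}$ that depends only on $x$.

Fix $y\in\Ra$. At most one $x$ has $\Delta_x(y)\ne0$, since $\phi_i(U)(y)$ takes only the values $0$ and $1$. At least one does, since otherwise $y$ would lie in the same part of every $A(z\gamma)$, contrary to the surjectivity in Lemma~\ref{partition}. Call this point $x=y\theta(z)$. If $\Delta_x(y)=-1$, then $\phi_i(U)(y)=1$ whenever $x\notin U$, and the sum in \eqref{eq:sum} is at least $n-1\ge2$ at $y$. Hence $\Delta_x(y)=1$, and $\phi_i(U)(y)=1$ exactly when $y\theta(z)\in U$.

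The map $\theta(z):\Ra\to\Ra$ is injective, because two points with the same image are separated by no $A(z\gamma)$. It is surjective, because moving a point outside its image from one part to another would contradict the injectivity in Lemma~\ref{partition}. Thus $\theta(z)$ is a permutation with
\[
A_i(z\gamma)=R_i\gamma^{-1}\theta(z)^{-1}\qquad\text{for all }i\text{ and all }\gamma\in H.
\]
These equations show that $\theta(z)\in\Sc$. They also determine $\theta(z)$, so $\theta$ is measurable and $\theta(\lambda z\gamma)=\lambda\theta(z)\gamma$.
\end{proof}

We record a consequence for use in Section~\ref{sec:final}. It says that depth is preserved up to an \emph{additive} constant.

\begin{corollary}\label{additive}
Suppose that the self-coupling $\Sigma$ has an equivariant map $\theta$ with values in $\Sc$. Let $B\subseteq\Sigma$ be bounded, let $\epsilon>0$ and fix $i$. There are $M$ and sets $B^p\subseteq B$ for $p\in\N$, with $\mu(B\setminus B^p)<\epsilon$, having the following property. If
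\[
z\in B^p,\quad z'\in B^{p'},\quad z\gamma=\lambda z',\quad d_i(\gamma)\le p,\quad t_i(\gamma)=p'-p,
\]
then $d_i(\lambda)\le p+M$.
\end{corollary}
\begin{proof}
We have $t\alpha(\gamma,\xi)=t(\gamma)+t\theta(\xi)-t\theta(\xi\cdot\gamma)$. So the differences $t_j\alpha(\gamma,\cdot)-t_j(\gamma)$ are tight. By Lemma~\ref{drift}, $\chi_j=t_j$ and $\Sigma$ is aligned.

Let $a=g_{ij}$ for some $j\ne i$. For $z\in B$ write $za^p=\lambda_p(z)\eta_p(z)$ with $\eta_p(z)\in X$. If $z=h\xi$ with $\xi\in X$, then $h$ lies in a fixed finite set, $\eta_p(z)=\xi\cdot a^p$, and
\[
\lambda_p(z)^{-1}=\alpha(a^{-p},\xi\cdot a^p)h^{-1}.
\]
By Lemma~\ref{ascend} the functions $d_i(\lambda_p^{-1})$ are tight on $B$. So are $t_i(\lambda_p)+p$, and hence so are $d_i(\lambda_p)-p$. By Proposition~\ref{walls} and Lemma~\ref{goodset}, there are $E\subseteq X$, of measure as near to $1$ as we wish, and $C$ such that $d_i\alpha(k,\eta)\le C$ whenever $k\in H^{(i)}$ and $\eta,\eta\cdot k\in E$. For suitable $E$ and $C$, each set
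\[
B^p=\{z\in B:\ \eta_p(z)\in E,\ d_i(\lambda_p(z))\le p+C,\ d_i(\lambda_p(z)^{-1})\le C\}
\]
therefore has the required measure.

The hypotheses on $\gamma$ imply that $k=a^{-p}\gamma a^{p'}$ lies in $H^{(i)}$. From $za^pk=\lambda z'a^{p'}$ we get $\eta_p(z)\cdot k=\eta_{p'}(z')$ and $\lambda=\lambda_p(z)\,\alpha(k,\eta_p(z))\,\lambda_{p'}(z')^{-1}$. By subadditivity, $d_i(\lambda)\le p+3C$.
\end{proof}

\section{An action on the ray system}\label{sec:image}

For the rest of the paper $G$ is a finitely generated group quasi-isometric to $H$. It is amenable, and it is finitely presented because $H$ is. Let $\Sigma$ be a coupling of $H$ with $G$, as in Fact~\ref{exists}. We denote its cocycle by $c$.

The quotient $\Theta=(\Sigma\times\Sigma)/G$ by the diagonal action is a coupling of $H$ with itself, with actions $\lambda[z,w]\gamma=[\lambda z,\gamma^{-1}w]$. Its fundamental domains are the images of $X\times Y$ and $Y\times X$, and its bounded sets are those contained in the image of a product of two bounded sets. The following argument is Furman's \cite{Furman}; see also \cite{BFS}.

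\begin{proposition}\label{rho}
There are a homomorphism $\rho:G\to\widehat\Sc$ and a measurable map $\tau:\Sigma\to\widehat\Sc$ such that $\tau(\lambda zg)=\lambda\tau(z)\rho(g)$ for $\lambda\in H$ and $g\in G$.
\end{proposition}
\begin{proof}
Let $\theta:\Theta\to\widehat\Sc$ be given by Theorem~\ref{taut}, and define on $\Sigma^3$
\[
\kappa(z_1,z_2,z_3)=\theta[z_1,z_2]\,\theta[z_2,z_3]\,\theta[z_1,z_3]^{-1}.
\]
This is invariant under the diagonal action of $G$ and under the actions of $H$ on the second and third coordinates. The quotient by these actions is $Y\times X\times X$, which has finite measure. The action of $H$ on the first coordinate conjugates $\kappa$. So for $x\in\Ra$ the point $x\kappa$ varies equivariantly under the stabiliser of $x$ in $H$, whose only finite orbit is $\{x\}$. By Lemma~\ref{finiteorbit}, $\kappa=1$ almost everywhere.

By Fubini's theorem we can fix $z_3$ so that $\tau(z)=\theta[z,z_3]$ satisfies $\tau(\lambda z)=\lambda\tau(z)$ and $\theta[z,w]=\tau(z)\tau(w)^{-1}$ almost everywhere. Since $[zg,wg]=[z,w]$, we get $\tau(z)^{-1}\tau(zg)=\tau(w)^{-1}\tau(wg)$ for almost all $(z,w)$. This element is therefore essentially constant, and we call it $\rho(g)$. It follows at once that $\rho$ is a homomorphism.
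\end{proof}

In proving Theorem~\ref{main} we are free to replace $G$ by a subgroup of finite index, $\Sigma$ by an invariant subset of positive measure, and $(\tau,\rho)$ by $(\tau u,u^{-1}\rho u)$ with $u\in\widehat\Sc$. Using these operations in turn, we arrange that $\rho$ and $\tau$ take their values in $\Sc$. For $g\in G$ we abbreviate $t(\rho(g))$ to $t(g)$. Then
\begin{equation}\label{eq:cohom}
c(g,\xi)=\tau(\xi)\rho(g)\tau(\xi\cdot g)^{-1},\qquad tc(g,\xi)=t(g)+t\tau(\xi)-t\tau(\xi\cdot g).
\end{equation}

\begin{lemma}\label{basic}
\begin{enumerate}[(i)]
\item $t(G)$ has finite index in $t(H)$.
\item If $a\in G$ and $t_j(a)>0$, then the functions $d_jc(a^m,\cdot)$ with $m\ge0$ are tight.
\end{enumerate}
\end{lemma}
\begin{proof}
If (i) fails, some non-zero homomorphism $\psi:t(H)\to\Z$ vanishes on $t(G)$. Then $\psi t\tau$ is an $H$-equivariant map $\Sigma/G\to\Z$, where $H$ acts on $\Z$ by translations through $\psi t$. This contradicts Lemma~\ref{finiteorbit}. In (ii), the Birkhoff limit of $t_jc(a^m,\xi)/m$ equals $t_j(a)$ by \eqref{eq:cohom}, so Lemma~\ref{ascend} applies.
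\end{proof}

\subsection*{Eventual translations}

\begin{lemma}\label{flux}
Let $a\in G$ have $t_i(a)=-p<0$, and put $U_m=R_i\rho(a)^{-m}$. There is a constant $C$ such that:
\begin{enumerate}[(i)]
\item for each finite $F\subset\Ra$, we have $|F\cap U_m|\le C$ for all large $m$;
\item for each $k\in G$ with $t_i(k)=0$, we have $|U_m\rho(k)\sd U_m|\le4C$ for all large $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:cohom}, $U_m=R_i\,\tau(\xi\cdot a^m)^{-1}\,h_m\,\tau(\xi)$, where $h_m=c(a^{-m},\xi\cdot a^m)$. The functions $|R_i\tau(\xi\cdot a^m)^{-1}\sd R_i|$, $d_i(h_m)$ and $t_i(h_m)-mp$ of $\xi$ are tight. Hence there is $C$ such that, for every $m\ge0$, the set $E_m$ of those $\xi$ with
\[
|U_m\sd R_i[mp]\tau(\xi)|\le C\quad\text{and}\quad|t_i\tau(\xi)|\le C
\]
has measure at least $3/4$. The probability that $R_i[mp]\tau(\xi)$ meets $F$ tends to $0$, which gives (i).

For (ii), choose $\xi$ with $\xi,\xi\cdot k\in E_m$. If $mp$ exceeds the depth of every element of $c(k,X)$, then
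\[
R_i[mp]\tau(\xi)\rho(k)=R_i[mp]\,c(k,\xi)\,\tau(\xi\cdot k)=R_i[mp+t_ic(k,\xi)]\,\tau(\xi\cdot k).
\]
Since $|t_ic(k,\xi)|\le2C$, the estimate follows.
\end{proof}

We shall use a theorem of Bieri and Strebel \cite[Theorem A]{BS} in the following form. If a finitely presented group without non-abelian free subgroups maps onto $\Z$, then the kernel is an ascending union of conjugates of one finitely generated subgroup.

\begin{proposition}\label{inH}
After conjugating $\rho$ by a permutation preserving each ray, and passing to a subgroup of finite index in $G$, the group $\rho(G)$ is a subgroup of $H$ of full Hirsch length.
\end{proposition}
\begin{proof}
Fix $i$. Choose $a$ with $t_i(a)=-p<0$, and put $b=\rho(a)$. By Lemma~\ref{flux}(i), only finitely many points $x$ have $xb^m\in R_i$ for all large $m$. So the orbits of $\langle b\rangle$ that lie inside $R_i$ have finite union, and no infinite orbit ends in $R_i$. Since $R_ib\sd R_i$ is finite, only finitely many orbits meet both $R_i$ and its complement, and each of them changes sides finitely often. Thus $R_i$ is the disjoint union of a finite set and finitely many infinite half-orbits $\{xb^{-m}:m\ge0\}$. Enumerate $R_i$ afresh, listing the finite set first and then interleaving the half-orbits. After the corresponding conjugation, $b$ acts on a cofinite part of $R_i$ as a translation, necessarily by $-p$. The sets $U_m\sd R_i[mp]$ now have bounded size. Let $K=\{k\in G:t_i(k)=0\}$. By Lemma~\ref{flux}(ii) there is an integer $C$ such that
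\begin{equation}\label{eq:flux}
\limsup_{q\to\infty}\bigl|R_i[q]\rho(k)\sd R_i[q]\bigr|\le C\qquad\text{for all }k\in K.
\end{equation}

Let $N$ consist of the elements of $G$ that fix all but finitely many points of $R_i$. It is normal in $G$ and contained in $K$. We claim that $K/N$ is locally finite.

Let $G$ act on the ultrapower of $\Ra$ by a non-principal ultrafilter on $\N$. Let $\Omega$ be the set of points represented by sequences $(i,q_\nu)$ with $q_\nu\to\infty$ along the ultrafilter. This set is $G$-invariant, and $N$ is the kernel of the action on it. Take such a point $x$, and let $T$ be the ultraproduct of the sets $R_i[q_\nu]$. By \eqref{eq:flux}, $|Tk\sd T|\le C$ for all $k\in K$. So Lemma~\ref{centre} gives a $K$-invariant set $Z$ with $|Z\sd T|\le4C$. Put $e=4C+1$. As $K$ is normal, $Za^e\sd Za^{-e}$ is $K$-invariant. It differs in at most $8C$ points from $Ta^e\sd Ta^{-e}$, which has $2ep$ points, $2e$ of them in $x\langle a\rangle$. Hence some point of $x\langle a\rangle$ has a $K$-orbit of size at most $2ep+8C$, and by normality so does $x$. Thus $K/N$ embeds in a Cartesian power of a finite symmetric group, and the claim follows.

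By the theorem of Bieri and Strebel, $K/N$ is an ascending union of conjugates in $G/N$ of a finitely generated, and hence finite, subgroup. These conjugates all have the same order, so $K/N$ is finite. Therefore $N\langle a\rangle$ has finite index in $G$, and its elements eventually translate $R_i$. Do this for each $i$ and intersect the resulting subgroups. The image has full Hirsch length by Lemma~\ref{basic}(i).
\end{proof}

\subsection*{Primitivity}

We now assume that $\rho(G)\le H$. Any $\rho(G)$-invariant structure on $\Ra$ can be transported by $\tau(z)^{-1}$. The result depends only on the class of $z$ in the finite measure space $\Sigma/G$, and so is a random structure on $\Ra$ whose law is $H$-invariant.

\begin{proposition}\label{image}
The group $\rho(G)$ contains $\Alt(\Ra)$ and has finite index in $H$.
\end{proposition}
\begin{proof}
By Theorem~\ref{primitive} it suffices to prove primitivity. We begin with transitivity. Let $O\subseteq\Ra$ be invariant. Then $O\cap R_1$ is eventually periodic, and every non-zero $t_1(g)$ with $g\in G$ is a period. Let $q$ be its density, and give $x\in\Ra$ the weight $1_O(x)-q$. For $U$ close to $R_1$, let $I(U)$ be the weight of $U\setminus R_1$ minus the weight of $R_1\setminus U$. As the weights are invariant, $I(U\rho(g))-I(U)$ does not depend on $U$. Taking $U=R_1[\ell]$ with $\ell$ large shows that it is zero. So $F(z)=I(R_1\tau(z))$ is a function on $\Sigma/G$. Since $R_1g_{21}^m=R_1[m]$, we have
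\[
F(z)-F(g_{21}^mz)=\bigl|\{\ell<m:(1,\ell)\in O\tau(z)^{-1}\}\bigr|-qm.
\]
The left-hand sides form a tight family. The law of the random set $O\tau(z)^{-1}$ is invariant under $\FSym(\Ra)$, so by de Finetti's theorem it is a mixture of Bernoulli laws. By the central limit theorem, tightness forces the Bernoulli parameter to be almost surely $0$ or $1$. Hence $O$ is empty or all of $\Ra$. The same argument shows that every subgroup of finite index in $G$ is transitive.

Now take an invariant partition of $\Ra$. Its parts all have the same size. If they are finite, consider the part containing a given point $x$ in the transported partition. By Lemma~\ref{finiteorbit}, applied to the stabiliser of $x$ in $H$, this part is $\{x\}$. So the parts are singletons.

Suppose that the parts are infinite. Each is then preserved by the finitary elements of $\rho(G)$. So $G$ permutes the parts transitively through an abelian quotient, and they all have the same stabiliser. Some part meets some $R_i$ in an infinite set, and hence they all do. Choose $a\in G$ with $t_i(a)\ne0$. A cofinite subset of $R_i$ is covered by finitely many $\langle a\rangle$-orbits, so some part contains two points of one orbit. Thus some $a^m$ with $m\ne0$ preserves that part, and hence every part. As a cofinite subset of $R_i$ is covered by finitely many $\langle a^m\rangle$-orbits, there are only finitely many parts. Their stabiliser has finite index and is therefore transitive on $\Ra$. So there is just one part.
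\end{proof}

\section{Proving the Main Theorem}\label{sec:final}

It remains to show that $\rho$ has finite kernel. The example to be excluded is $(\Z/2)\wr H$, whose natural finite subgroups have order $2^rr!$ rather than $r!$. Multiplying $r$ by a constant would absorb this difference, and that is why we need the additive control of Corollary~\ref{additive}.

For $g\in G$ and $\xi\in X$ put $D_i(g,\xi)=d_ic(g,\xi)+t_i\tau(\xi)$. Lemma~\ref{depth} and \eqref{eq:cohom} give
\begin{equation}\label{eq:D}
\begin{split}
D_i(g^{-1},\xi\cdot g)&=D_i(g,\xi)+t_i(g),\\
D_i(gh,\xi)&\le\max\{D_i(g,\xi),\,D_i(h,\xi\cdot g)-t_i(g)\},
\end{split}
\end{equation}
with equality in the second line if the two terms differ. Let $G_0=\{g\in G:t(g)=0\}$ and $\delta=1/(8n)$. For $g\in G_0$, define the \emph{level} $\lev_i(g)$ to be the least $r\in\N$ such that $\mu\{D_i(g,\cdot)>r\}\le\delta$. Note that $\lev_i(g^{-1})=\lev_i(g)$.

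\begin{lemma}\label{level}
There is $M$ such that $\lev_i(gh)\le\max\{\lev_i(g),\lev_i(h)\}+M$ for all $g,h\in G_0$. Hence a product of $N$ elements of $G_0$ of level at most $r$ has level at most $r+M\lceil\log_2N\rceil$.
\end{lemma}
\begin{proof}
By \eqref{eq:D}, and since $2\delta\le1/2$, it suffices to find $M$ such that
\begin{equation}\label{eq:gap}
\mu\{D_i(g,\cdot)\le r\}\cdot\mu\{D_i(g,\cdot)>r+M\}\le\delta/2\qquad(g\in G_0,\ r\in\N).
\end{equation}
Form $\Theta$ from the present $\Sigma$ and $G$. It has the equivariant map $[z,w]\mapsto\tau(z)\tau(w)^{-1}$ to $\Sc$. The map $X\times X\to\Theta$ is piecewise measure-preserving and has fibres of bounded size, and its image $B$ is bounded. Choose $C\in\N$ with $\mu\{|t_i\tau|>C\}\le\delta/16$. Apply Corollary~\ref{additive} to $B$, obtaining sets $B^p$ and a constant $M_0$. Let $Z_r$ be the set of $(\xi,\eta)\in X\times X$ such that
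\[
|t_i\tau(\xi)|\le C,\quad|t_i\tau(\eta)|\le C,\quad[\xi,\eta]\in B^p\text{ for all }p\in\N\text{ with }|p-r|\le C.
\]
If the $\epsilon$ in the corollary is small enough, every $Z_r$ has measure at least $1-\delta/4$.

Suppose that $(\xi,\eta)$ and $(\xi\cdot g,\eta\cdot g)$ both lie in $Z_r$. This excludes a set of measure at most $\delta/2$. Suppose also that $D_i(g,\eta)\le r$. Put $p=r-t_i\tau(\eta)$ and $p'=r-t_i\tau(\eta\cdot g)$. Then $d_ic(g,\eta)\le p$ and $t_ic(g,\eta)=p'-p$, so that $p,p'\ge0$. Moreover
\[
[\xi,\eta]\,c(g,\eta)=c(g,\xi)\,[\xi\cdot g,\eta\cdot g].
\]
The corollary gives $d_ic(g,\xi)\le p+M_0$, and so $D_i(g,\xi)\le r+M_0+2C$. As $\xi$ and $\eta$ are independent, \eqref{eq:gap} holds with $M=M_0+2C$. The last assertion follows by repeated halving of the product.
\end{proof}

\begin{proposition}\label{kernel}
The kernel of $\rho$ is finite.
\end{proposition}
\begin{proof}
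For each $i$, use Lemma~\ref{basic}(i) to choose $a_i\in G$ with $t_i(a_i)<0$ and $t_j(a_i)>0$ for all $j\ne i$. By Lemma~\ref{basic}(ii) there is $C\ge0$ such that each of the functions $D_i(a_i^{-m},\cdot)$ and $D_j(a_i^m,\cdot)$, for $m\ge0$ and $j\ne i$, exceeds $C$ with probability at most $\delta/4$.

Suppose that the kernel is infinite. By (C2) and Lemma~\ref{depth}(iv), $\max_id_ic(k,\xi)$ tends to infinity, uniformly in $\xi$, as $k$ runs through the kernel. So we can fix $k\in\ker\rho$ and an index $i$ such that $D_i(k,\cdot)>C$ with probability at least $1/(2n)$. Put $a=a_i$ and $p=-t_i(a)$. For $g\in G_0$ and $m\ge0$ write $g_m=a^mga^{-m}$. From \eqref{eq:D} we obtain, for $j\ne i$,
\begin{align*}
D_j(g_m,\xi)&\le\max\{D_j(a^m,\xi),\ D_j(g,\xi\cdot a^m),\ D_j(a^m,\xi\cdot g_m)\},\\
D_i(g_m,\xi)-mp&\le\max\{D_i(a^{-m},\xi\cdot a^m),\ D_i(g,\xi\cdot a^m),\ D_i(a^{-m},\xi\cdot a^mg)\},
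\end{align*}
with equality in the second line when the middle term exceeds the other two. Hence for each $g\in G_0$ there is a constant $C_g$ such that
\begin{equation}\label{eq:upper}
\lev_i(g_m)\le mp+C_g\quad\text{and}\quad\lev_j(g_m)\le C_g\quad(j\ne i).
\end{equation}
Since $1/(2n)-\delta/2>\delta$, the case of equality gives
\begin{equation}\label{eq:lower}
\lev_i(k_m)>mp.
\end{equation}

Let $r$ be large, and put $q=\lceil\log^2r\rceil$ and $N=\lfloor r/q\rfloor$. We claim that the $2^N$ elements
\[
k_q^{e_1}k_{2q}^{e_2}\cdots k_{Nq}^{e_N}\qquad(e_1,\ldots,e_N\in\{0,1\})
\]
of the kernel are distinct. Otherwise, looking at the last exponent at which two equal products differ, we could write some $k_{mq}$ as a product of at most $2N$ elements $k_{m'q}^{\pm1}$ with $m'<m$. By \eqref{eq:upper} and Lemma~\ref{level}, $\lev_i(k_{mq})\le(m-1)qp+O(\log r)$. For large $r$ this contradicts \eqref{eq:lower}.

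By Proposition~\ref{image}, $\rho(G)$ contains the $3$-cycle on $(i,\ell)$, $(i,\ell+1)$, $(i,\ell+2)$ for every $\ell$. Lift these to elements $s\in G_0$ for the $p$ consecutive values of $\ell$ starting at $d_i(\rho(a)^{-1})$. The images of the conjugates $s_m$ with $0\le m<r$ are the $3$-cycles on consecutive points in an interval of $rp+2$ points of $R_i$. Every even permutation of this interval is a product of $O(r^2)$ of them. Lift each even permutation in this way, and multiply by the $2^N$ elements above. We obtain a set $F\subset G_0$ with $|F|\ge2^N(rp)!$. By \eqref{eq:upper} and Lemma~\ref{level}, uniformly for $g\in F$,
\[
\lev_i(g)\le rp+O(\log r)\quad\text{and}\quad\lev_j(g)=O(\log r)\quad(j\ne i).
\]

Choose $C'$ so that $\max_j|t_j\tau|>C'$ with probability at most $1/8$. For each $g\in F$, with probability at least $1/2$ we have, for all $j$,
\[
D_j(g,\xi)\le\lev_j(g),\qquad|t_j\tau(\xi)|\le C',\qquad|t_j\tau(\xi\cdot g)|\le C'.
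\]
So there is a single $\xi$ at which this holds for at least half of the elements $g\in F$. For those $g$, the vector $tc(g,\xi)$ takes boundedly many values, and $d_jc(g,\xi)\le r_j$ for fixed integers $r_j$ with $\sum r_j=rp+O(\log r)$. The map $c(\cdot,\xi)$ has fibres of bounded size, so Lemma~\ref{depth}(iv) gives
\[
2^N(rp)!\le O(1)\cdot\bigl(rp+O(\log r)\bigr)!\le(rp)!\,e^{O(\log^2r)}.
\]
This is false for large $r$, since $N$ has order $r/\log^2r$.
\end{proof}

\main

\begin{proof}
Finite kernels and passage to subgroups of finite index do not change the quasi-isometry type, so the condition is sufficient. Conversely, let $G$ be quasi-isometric to $H_n$ and let $\rho$ be given by Proposition~\ref{rho}. By Propositions \ref{inH}, \ref{image} and \ref{kernel}, a conjugate of $\rho$ maps a finite index subgroup of $G$, with finite kernel, onto a finite index subgroup of $H_n$. This conjugate has the required properties on the whole of $G$.
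\end{proof}

\largesub

\begin{proof}
The group $G$ is finitely generated by \cite{CKM}. Assume (i), and apply Theorem~\ref{main} to $\mathcal W\wr\Gamma$. The image of $\rho$ contains $\Alt(\Ra)$, which is infinite and simple and has trivial centraliser in $\Sym(\Ra)$. So the image of every infinite normal subgroup of $\mathcal W\wr\Gamma$ contains $\Alt(\Ra)$. The base is a normal subgroup of finite exponent, so it must be finite, and every $W_j$ is trivial. Likewise no two infinite normal subgroups can commute. The groups $\Alt(\Omega_j)$ are normal in $\Gamma$, so $k=1$. This proves (ii).

If (ii) holds, then $\mathcal W\wr\Gamma=\Gamma$ contains $\Alt(\Ra)$ and has full Hirsch length. It therefore has finite index in $H_n$, which gives (iii). That (iii) implies (i) is clear.
\end{proof}

\end{document}
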